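\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[De Leeuw's Theorem for Amenable Groups]
{De Leeuw's Compactification Theorem for Non-commutative $L_p$-Spaces of Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an amenable locally compact group and let $1<p<\infty$.
We prove that a bounded continuous function on $G$ has the same Fourier multiplier norm on $L_p(VN(G))$ as on $L_p(VN(\Gamma))$, where $\Gamma$ is $G$ with the discrete topology or, more generally, any dense subgroup of $G$ with the discrete topology.
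It follows that de Leeuw's restriction theorem holds, with constant one, for every closed amenable subgroup of every locally compact group.
These statements concern the ordinary operator norm, and no unimodularity is assumed.
We also show that if the amenable group $G$ has no open abelian subgroup, then every bounded Fourier multiplier on $L_p(VN(G))$ is completely bounded with the same norm.
\end{abstract}

\maketitle

\section{Introduction}

Two basic principles for Fourier multipliers go back to de Leeuw \cite{dL}.
His \emph{compactification theorem} says that a bounded continuous function on $\R^n$ has the same $L_p$ multiplier norm whether the frequency space $\R^n$ carries its usual topology or the discrete one.
His \emph{restriction theorem} says that this norm does not increase when the function is restricted to a subgroup.
Both results extend to all locally compact abelian groups (see Saeki \cite{Sa} and Lohou\'e \cite{Lo}).

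For a general locally compact group $G$, the $L_p$-space of the dual group is replaced by the non-commutative space $L_p(VN(G))$.
We write $\|m\|_{M_p(G)}\in[0,\infty]$ for the norm on this space of the Fourier multiplier $\la(s)\mapsto m(s)\la(s)$, and we write $G_d$ for $G$ with the discrete topology.
The problem of extending de Leeuw's theorems to this setting was studied by Caspers, Parcet, Perrin and Ricard \cite{CPPR}.
They proved that $\|m\|_{M_p(G_d)}\le\|m\|_{M_p(G)}$ if $G_d$ is amenable.
They proved the opposite inequality if $G$ is \emph{approximable by discrete subgroups}, i.e.\ if $G$ has lattices with arbitrarily small fundamental domains.
The latter hypothesis is also imposed on the subgroup in their restriction theorems, together with a condition on the modular functions.
Local versions for discrete subgroups were obtained later in \cite{CJKM}.

Approximability by discrete subgroups is a severe requirement, since a connected Lie group with this property is nilpotent.
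These results therefore left the compactification theorem open for the motion group of the plane, for the $ax+b$ group, and for nilpotent Lie groups without lattices.
For $SO(3)$ they give neither of the two inequalities.
If $G_d$ is amenable, the completely bounded version of the theorem follows from transference to Schur multipliers (see \cite{NR}, \cite{CS} and \cite{LS}).
This does not determine the ordinary norms, which differ from the completely bounded ones already for $G=\R$.

In this paper we settle the problem for all amenable groups.

\begin{theorem}\label{T1}
Let $1<p<\infty$, let $G$ be an amenable locally compact group, and let $\Gamma$ be a dense subgroup of $G$ equipped with the discrete topology.
Then every bounded continuous function $m$ on $G$ satisfies
\[
\|m\|_{M_p(G)}=\|m|_\Gamma\|_{M_p(\Gamma)}.
\]
In particular, $\|m\|_{M_p(G)}=\|m\|_{M_p(G_d)}$.
\end{theorem}

The group $\Gamma$ need not be amenable.
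For instance, it may be a dense free subgroup of $SO(3)$.
We also obtain the following form of the restriction theorem, in which nothing is assumed about the ambient group.

\begin{theorem}\label{T2}
Let $1<p<\infty$ and let $\pi:H\to G$ be an injective continuous homomorphism of locally compact groups.
If $H$ is amenable, then every bounded continuous function $m$ on $G$ satisfies
\[
\|m\circ\pi\|_{M_p(H)}\le\|m\|_{M_p(G)},
\]
with equality when $\pi$ has dense range.
In particular, $\|m|_H\|_{M_p(H)}\le\|m\|_{M_p(G)}$ for every closed amenable subgroup $H$ of $G$.
\end{theorem}

The proof of Theorem \ref{T1} depends on whether $G$ is commutative near the identity.
If it is, we construct a cross-section in the dual of an abelian subgroup of $\Gamma$.
If it is not, we find arbitrarily large matrix algebras whose frequencies are concentrated at the identity.
The second case has a consequence with no abelian counterpart.

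\begin{theorem}\label{T3}
Let $1<p<\infty$ and let $G$ be an amenable locally compact group with no open abelian subgroup.
Then every bounded Fourier multiplier on $L_p(VN(G))$ is completely bounded, and its two norms are equal.
\end{theorem}

This applies to every non-abelian connected amenable group.
The conclusion is false for infinite abelian groups when $p\neq2$ (see \cite{Pi} and \cite{Ar}).
The closest results of this kind that we know are those of Lafforgue and de la Salle \cite{LS} for Schur multipliers over non-atomic measure spaces, of Ricard \cite{Ri} for quantum tori, and of Losert \cite{Los} for the Fourier algebra of $SL(2,\R)$.

We collect the necessary facts on $L_p$-spaces and multipliers in \S2.
In \S3 we study elements concentrated at one frequency and prove the inequality $\|m|_\Gamma\|_{M_p(\Gamma)}\le\|m\|_{M_p(G)}$.
The opposite inequality is proved in \S4 for groups without open abelian subgroups, along with Theorem \ref{T3}, and in \S5 for the remaining groups.
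Theorems \ref{T1} and \ref{T2} are deduced at the end of \S5.
Examples are given in \S6, and the last of them shows that amenability cannot be omitted.

\section{Preliminaries}

We use Haagerup's $L_p$-spaces, for which we refer to \cite{Te1} and \cite{FK}.
Let $M$ be a von Neumann algebra with a normal semifinite faithful weight.
Let $\cR$ be the crossed product of $M$ by the modular group, with its trace $\tau$ and dual action $\theta$, and let $D$ be the density of the dual weight.
Then $L_p(M)$ consists of the $\tau$-measurable operators $x$ with $\theta_r(x)=e^{-r/p}x$.
The canonical functional on $L_1(M)$ is denoted by $\tr$.
For $0<\re z<1$ we put
\[
L(z)=\{x:\theta_r(x)=e^{-rz}x\}=L_{1/\re z}(M)\,D^{i\operatorname{Im}z},
\]
with the norm inherited from $L_{1/\re z}(M)$.
The singular numbers of $x\in L(z)$ are $\mu_t(x)=\|x\|t^{-\re z}$.
In particular, $L(z)\subseteq L_1(\cR,\tau)+\cR$.

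\begin{lemma}\label{Lcore}
Let $\Phi:\cR_1\to\cR_2$ be a normal unital positive map between two such crossed products.
Suppose that $\Phi$ commutes with the dual actions and that $\tau_2\circ\Phi\le c\,\tau_1$.
Then $\Phi$ acts between the corresponding spaces $L(z)$ with norm at most $c^{\re z}$.
\end{lemma}

\begin{proof}
The map $\Phi$ is contractive on $\cR_1$ and has norm at most $c$ on $L_1(\cR_1,\tau_1)$.
Its extension to the sum of these spaces commutes with the dual actions.
By the formula for the $K$-functional, it satisfies $\int_0^c\mu_t(\Phi x)\,dt\le c\int_0^1\mu_t(x)\,dt$.
For $x\in L(z)$ this reads $c^{1-\re z}\|\Phi x\|\le c\|x\|$.
\end{proof}

Now let $M=VN(G)$ with its Plancherel weight.
We denote by $A(G)$ and $B(G)$ the Fourier and Fourier--Stieltjes algebras, and by $A_c(G)$ the compactly supported elements of $A(G)$.
Let $u\in B(G)$ be positive definite with $u(e)=1$.
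The map $\la(s)\mapsto u(s)\la(s)$ is normal, unital and completely positive.
It preserves the weight and commutes with the modular group.
Hence
\[
T_u(\la(s)D^{it})=u(s)\la(s)D^{it}
\]
defines a normal unital completely positive map on $\cR$ which preserves $\tau$ and commutes with $\theta$ (see \cite[\S4]{HJX}).
By Lemma \ref{Lcore}, $T_u$ is a contraction on every $L(z)$.
Taking linear combinations, we obtain $T_u$ for all $u\in B(G)$, with $\|T_u\|\le4\|u\|_{B(G)}$ and
\begin{equation}\label{Fcov}
T_u(\la(s)x\la(t))=\la(s)\,T_{u(s\,\cdot\,t)}(x)\,\la(t)\qquad(s,t\in G).
\end{equation}

By duality, the bounded and completely bounded multiplier norms for $p$ agree with those for the conjugate exponent $p'$.
\emph{We therefore assume from now on that $2\le p<\infty$.}
The Fourier transform $j_p(f)=\la(f)D^{1/p}$ is a contraction from $L_{p'}(G)$ into $L_p(VN(G))$ with dense range, and $j_2$ is unitary (see \cite{Te2}).
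We use $j_2$ to identify $L_2(G)$ with $L_2(VN(G))$.
For $m\in L_\infty(G)$ we have, by definition,
\[
\|m\|_{M_p(G)}=\sup\{\|j_p(mf)\|_p: f\in C_c(G),\ \|j_p(f)\|_p\le1\}.
\]
The completely bounded norm $\|m\|_{M_p^{cb}(G)}$ is obtained by allowing $M_n$-valued $f$ and using the norm of $L_p(M_n\otimes VN(G))$.
For $u\in B(G)$ we have $T_uj_p(f)=j_p(uf)$.

In what follows, $H$ is called an \emph{admissible} group for $G$ if either $H=G$, or $H$ is a dense subgroup of $G$ with the discrete topology.
Functions on $G$ act on $L_p(VN(H))$ through their restrictions, which we do not indicate in the notation.

\begin{lemma}\label{Lreg}
Let $H$ be admissible for $G$.
Let $m$ be bounded and continuous on $G$, or merely in $L_\infty(G)$ if $H=G$.
\begin{enumerate}
\item If $k\in C_c(G)$ is a probability density and $v\in A_c(G)$, then $u=v\,(k*m)$ belongs to $A_c(G)$, and
\[
\|T_ux\|_p\le\|m\|_{M_p(H)}\|T_vx\|_p\qquad(x\in L_p(VN(H))).
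\]
\item If $G$ is amenable, there is a net $u_\alpha\in A_c(G)$ such that $\|u_\alpha\|_{M_p(H)}\le\|m\|_{M_p(H)}$ and
\[
\|m\|_{M_p(G)}\le\liminf\|u_\alpha\|_{M_p(G)},\qquad
\|m\|_{M_p^{cb}(G)}\le\liminf\|u_\alpha\|_{M_p^{cb}(G)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On the support of $v$, the function $k*m$ agrees with a convolution of two bounded compactly supported functions.
Thus $u\in A_c(G)$.
For $t\in H$, the translate $m(t^{-1}\cdot)$ has the same norm in $M_p(H)$ as $m$, since multiplication by $\la(t)$ is an isometry.
If $H$ is a dense subgroup, a pointwise limit shows that $\|m(t^{-1}\cdot)\|_{M_p(H)}\le\|m\|_{M_p(H)}$ for all $t\in G$.
Integration in $t$ gives $\|k*m\|_{M_p(H)}\le\|m\|_{M_p(H)}$.
This proves the inequality for $x=j_p(f)$ with $f\in C_c(H)$, and hence for all $x$.

(2) Let $k$ run through an approximate identity.
By amenability, we may let $v$ run through normalized positive definite functions in $A_c(G)$ which tend to $1$ uniformly on compact sets.
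The maps $T_v$ are contractions, so (1) gives the first estimate.
The other two hold because $u_\alpha f\to mf$ in $L_{p'}(G)$ for every $f\in C_c(G)$.
\end{proof}

We shall use Raynaud's description of ultrapowers \cite{Ra}.
For a von Neumann algebra $M$ and an ultrafilter $\cU$, there is a von Neumann algebra $\cM$ containing the $C^*$-algebra ultrapower $M_\cU$ such that $L_q(M)_\cU=L_q(\cM)$ for $1\le q<\infty$.
These identifications respect norms, products, adjoints, the functional $\tr$, and powers of positive elements.

Finally, for a bounded continuous function $m$ on $G$, we let $\|m\|_{S_p}$ be the least constant $C$ such that
\[
\big\|[m(s_as_b^{-1})c_{ab}]\big\|_p\le C\,\big\|[c_{ab}]\big\|_p
\]
for all $n$, all $s_1,\dots,s_n\in G$ and all $[c_{ab}]\in M_n$.
The norms here are Schatten norms, and the points $s_a$ may be repeated.
By \cite[Theorem 1.19]{LS}, this is the completely bounded norm of the Schur multiplier with kernel $m(st^{-1})$ on $S_p(L_2(G))$.
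The transference theorem of Caspers and de la Salle \cite{CS} then gives
\begin{equation}\label{FCS}
\|u\|_{M_p^{cb}(G)}\le\|u\|_{S_p}\qquad\text{for $G$ amenable and $u\in A_c(G)$.}
\end{equation}
No countability assumption is needed here, since $u$ and any compactly supported test function live on a $\sigma$-compact open subgroup.

\section{Concentrated Elements and Restriction}

Let $H$ be admissible for $G$, let $\cU$ be an ultrafilter on a set $I$, and write $L_p(VN(H))_\cU=L_p(\cM)$.
The operators $T_u$ act coordinatewise on this space.
We say that $x\in L_p(\cM)$ is \emph{concentrated at} $s\in G$ if
\[
T_ux=u(s)x\qquad\text{for all }u\in B(G).
\]
Such elements form a closed subspace.
Translations are norm continuous on $B(G)$, so (\ref{Fcov}) has the following consequence.
If $x$ is concentrated at $e$, and if $s_i,t_i\in H$ converge in $G$ along $\cU$ to $s$ and $t$, then
\begin{equation}\label{Fmove}
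(\la(s_i))\,x\,(\la(t_i))\ \text{ is concentrated at }st.
\end{equation}

\begin{lemma}\label{Ltest}
Let $x_1,\dots,x_l\in L_p(\cM)$ be concentrated at $s_1,\dots,s_l$.
If $m$ is bounded and continuous on $G$ and $\|m\|_{M_p(H)}<\infty$, then
\[
\Big\|\sum_jm(s_j)x_j\Big\|_p\le\|m\|_{M_p(H)}\Big\|\sum_jx_j\Big\|_p.
\]
\end{lemma}

\begin{proof}
Choose $v\in A_c(G)$ equal to $1$ at every $s_j$.
The inequality in Lemma \ref{Lreg}(1) passes to the ultrapower.
It gives the assertion with $(k*m)(s_j)$ in place of $m(s_j)$.
Now let $k$ run through an approximate identity.
\end{proof}

The next lemma plays the role of the estimates for almost multiplicative maps in \cite{CPPR}.
For a neighborhood $U$ of $e$ in $G$, let $\Sigma(U)$ be the closed convex hull in $L_1(VN(H))$ of the elements $\eta\eta^*$, where $\eta\in L_2(H)$ is a unit vector vanishing outside $U$.

\begin{lemma}\label{Lroot}
Suppose that the neighborhoods $U_i$ shrink to $e$ along $\cU$.
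Let $h_i\in\Sigma(U_i)$ and $h=(h_i)\in L_1(\cM)$.
Then $h^{1/p}$ is concentrated at $e$.
\end{lemma}

\begin{proof}
It is enough to consider $T=T_u$ with $u$ positive definite and $u(e)=1$.
We first show that
\begin{equation}\label{Fhalf}
\tr\big(T(g^{1/2})g^{1/2}\big)\ge2\inf_U\re u-1\qquad(g\in\Sigma(U)).
\end{equation}
By continuity of the square root, we may assume that $g=\sum_{j=1}^l\eta_j\eta_j^*$, where the $\eta_j$ vanish outside $U$ and $\sum\|\eta_j\|_2^2=1$.
Let $\eta$ be the $l\times l$ matrix with first row $(\eta_1,\dots,\eta_l)$ and all other rows zero.
Then $|\eta^*|=e_{11}\otimes g^{1/2}$.
The two matrices
\[
P_\pm=\begin{pmatrix}|\eta^*|&\pm\eta\\ \pm\eta^*&|\eta|\end{pmatrix}
\]
are positive, so $\tr(T(P_+)P_-)\ge0$ by complete positivity.
Since $T$ is contractive on $L_2$, this yields
\[
\tr\big(T(g^{1/2})g^{1/2}\big)+1\ge2\re\tr(T(\eta)\eta^*)=2\sum_j\int_H\re u\,|\eta_j|^2,
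\]
and (\ref{Fhalf}) follows.

Next, put $F_i(z)=\tr(T(h_i^z)h_i^{1-z})$ for $0<\re z<1$.
By H\"older's inequality, $|F_i|\le1$.
The functional calculus shows that $z\mapsto h_i^z$ is analytic with values in $L_1(\cR,\tau)+\cR$.
Hence $z\mapsto T(h_i^z)h_i^{1-z}$ is complex differentiable for the measure topology.
It takes values in $L_1(VN(H))$, where this topology agrees with the norm topology.
Thus $F_i$ is analytic.

By (\ref{Fhalf}), the non-negative harmonic functions $1-\re F_i$ tend to $0$ at $z=1/2$.
By Harnack's inequality, they also tend to $0$ at $z=1/p$.
Therefore $\tr(T(h^{1/p})h^{1/p'})=1$.
Since $\|T(h^{1/p})\|_p\le1$ and $L_p(\cM)$ is strictly convex, we get $T(h^{1/p})=h^{1/p}$.
\end{proof}

We now follow the scheme of \cite{CPPR}, with one change: we average over a subgroup in its locally compact topology.
Its amenability as a discrete group is then irrelevant.

\begin{proposition}\label{Pres}
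Let $K$ be a closed amenable subgroup of a locally compact group $G$.
Let $\Gamma$ be any subgroup of $K$, with the discrete topology.
Then $\|m\|_{M_p(\Gamma)}\le\|m\|_{M_p(G)}$ for every bounded continuous function $m$ on $G$.
\end{proposition}

\begin{proof}
We take $H=G$.
By Reiter's condition, there is a net of probability densities $g_i\in C_c(K)$ such that $\|g_i(s^{-1}\cdot)-g_i\|_1\to0$ for every $s\in K$.
After enlarging the index set, we may also choose neighborhoods $U_i$ of $e$ in $G$ which shrink to $e$.
Let $\cU$ refine the order filter.
Choose a neighborhood $V_i$ of $e$ such that $tV_it^{-1}\subseteq U_i$ for all $t\in\supp g_i$, and a unit vector $\eta_i\in L_2(G)$ vanishing outside $V_i$.
Put
\[
h_i=\int_Kg_i(t)\,\la(t)\eta_i\eta_i^*\la(t)^*\,dt,\qquad h=(h_i).
\]
The unit vectors $\la(t)\eta_i\la(t)^*$ with $t\in\supp g_i$ vanish outside $U_i$.
Hence $h_i\in\Sigma(U_i)$, and $\tr(h\la(s))=0$ for $s\ne e$.
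By the choice of $g_i$, the element $h$ commutes with $\la(s)$ for all $s\in K$.

For a finitely supported function $a$ on $\Gamma$, write $\la(a)=\sum a(s)\la(s)\in VN(G)$, and let $\la_\Gamma(a)$ be the corresponding element of $VN(\Gamma)$.
The moments of $|\la(a)|^2$ in the state $\tr(h\,\cdot)$ equal those of $|\la_\Gamma(a)|^2$ in the canonical trace.
Since $\la(a)$ commutes with $h$, we obtain
\[
\|\la(a)h^{1/p}\|_p^p=\tr(h|\la(a)|^p)=\|\la_\Gamma(a)\|_p^p.
\]
By Lemma \ref{Lroot} and (\ref{Fmove}), $\la(s)h^{1/p}$ is concentrated at $s$.
Lemma \ref{Ltest} now gives $\|\la_\Gamma(ma)\|_p\le\|m\|_{M_p(G)}\|\la_\Gamma(a)\|_p$.
\end{proof}

\section{Groups without Open Abelian Subgroups}

We shall detect large matrix algebras by the failure of polynomial identities, an idea which goes back to Kaplansky \cite{Ka}.
The required group elements are provided by the following lemma.

\begin{lemma}\label{Lwords}
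Suppose that $G$ has no open abelian subgroup, and let $H$ be admissible for $G$.
For every $l$ and every neighborhood $U$ of $e$ in $G$, there are $t_1,\dots,t_l\in U\cap H$ such that
\[
t_1\cdots t_l\ne t_{\sigma(1)}\cdots t_{\sigma(l)}
\]
for every permutation $\sigma\neq id$.
\end{lemma}

\begin{proof}
Fix $\sigma\ne id$.
The tuples for which the two products agree form a closed subset of $G^l$.
Suppose that it has an interior point $(t_1,\dots,t_l)$.
Choose $i<j$ such that $t_j$ precedes $t_i$ in the permuted product.
Replace $t_i$ by $xt_i$ and $t_j$ by $yt_j$, and move $x$ and $y$ to the left in both products.
We obtain inner automorphisms $\alpha,\beta,\alpha',\beta'$ such that
\[
\alpha(x)\beta(y)=\beta'(y)\alpha'(x)
\]
for all $x,y$ near $e$.
Taking $y=e$ and then $x=e$ shows that $\alpha=\alpha'$ and $\beta=\beta'$ near $e$.
Thus some neighborhood of $e$ consists of commuting elements.
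It generates an open abelian subgroup, contrary to the hypothesis.

The tuples with the required property therefore form a dense open subset of $G^l$.
This set meets $(U\cap H)^l$ because $H$ is dense in $G$.
\end{proof}

In the next two proofs, $I$ is the directed set of neighborhoods of $e$ in $G$, the ultrafilter $\cU$ refines its order filter, and $L_p(\cM)=L_p(VN(H))_\cU$.

\begin{lemma}\label{Lunits}
Under the hypotheses of Lemma {\rm\ref{Lwords}}, for every $k$ there are a positive unit vector $x\in L_p(\cM)$ and contractions $w_1,\dots,w_k\in\cM$ such that $w_i^*w_jx=\delta_{ij}x$ and every $w_ixw_j^*$ is concentrated at $e$.
\end{lemma}

\begin{proof}
For each $U\in I$, choose $t_{1,U},\dots,t_{2k,U}$ by Lemma \ref{Lwords}.
Let $v_j=(\la(t_{j,U}))_U$, and let $\cB\subseteq\cM$ be the $C^*$-algebra generated by these unitaries.
Consider the standard polynomial
\[
S=\sum_\sigma\operatorname{sgn}(\sigma)\,v_{\sigma(1)}\cdots v_{\sigma(2k)}=(S_U)_U.
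\]
Each $S_U$ is a finite linear combination of group elements, and $t_{1,U}\cdots t_{2k,U}$ has coefficient $1$ in it.
Choose a unit vector $\eta_U\in L_2(H)$, vanishing outside $U$, whose translates by the distinct elements in this combination have disjoint supports.
Then $\|S_U\eta_U\|_2\ge1$.
Put $h=(\eta_U\eta_U^*)_U$ and $\omega=\tr(h\,\cdot)$, so that $\omega(S^*S)\ge1$.

Let $\pi_\omega$ be the GNS representation of $\cB$ associated with $\omega$.
Since $\pi_\omega(S)\ne0$, there is an irreducible representation $\rho$ of $\cB$ which factors through $\pi_\omega$ and satisfies $\rho(S)\neq0$.
By the Amitsur--Levitzki theorem \cite{AL}, the standard polynomial of degree $2k$ vanishes on matrices of size at most $k$.
Hence $\dim\rho>k$.
Fix a $k$-dimensional subspace of the space of $\rho$.
By Kadison's transitivity theorem, the elements of $\cB$ reduced by this subspace form a $C^*$-algebra which maps onto $M_k$.
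The cone $C_0(0,1]\otimes M_k$ is projective (see \cite{Lor}), so evaluation at $1$ lifts to a $*$-homomorphism
\[
\phi:C_0(0,1]\otimes M_k\to\cB.
\]

Choose $f,g\in C_0(0,1]$ with values in $[0,1]$ such that $fg=g$ and $g(1)=1$.
Put $w_j=\phi(f\otimes e_{j1})$ and $c=\phi(g\otimes e_{11})$.
Then $w_i^*w_jc=\delta_{ij}c$ and $\rho(c)\ne0$.
Thus $\pi_\omega(c)\ne0$, and there is $b\in\cB$ with $\omega(b^*c^2b)>0$.
This means that $cb$ does not vanish on the support of $h$.
Hence $cb\,h^{1/p}b^*c\neq0$, and we let $x$ be its normalization.
By Lemma \ref{Lroot}, $h^{1/p}$ is concentrated at $e$.
By (\ref{Fmove}), the elements concentrated at $e$ form a $\cB$-bimodule.
This proves the lemma.
\end{proof}

The following proposition does not require amenability.

\begin{proposition}\label{PSchur}
Suppose that $G$ has no open abelian subgroup, and let $H$ be admissible for $G$.
Then $\|m\|_{S_p}\le\|m\|_{M_p(H)}$ for every bounded continuous function $m$ on $G$.
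\end{proposition}

\begin{proof}
By continuity, it suffices to consider points $s_1,\dots,s_n\in H$.
Given $k$, take $x$ and $w_1,\dots,w_k$ from Lemma \ref{Lunits}.
For each fixed $a$, the vectors
\[
\xi_{a,j}=\la(s_a)w_jx^{p/2}w_j^*\la(s_a)^*\qquad(1\le j\le k)
\]
are orthonormal in $L_2(\cM)$.
By Bessel's inequality, the mean of $|\langle\xi_{a,i},\xi_{b,j}\rangle|^2$ over $i$ and $j$ is at most $1/k$.
We can therefore choose $j_1,\dots,j_n$ such that
\[
\sum_{a\ne b}|\langle\xi_{a,j_a},\xi_{b,j_b}\rangle|^2\le n^2/k.
\]
Put $z_a=\la(s_a)w_{j_a}$.
Then $z_a^*z_ax=x$, and for $a\ne b$ we have
\begin{equation}\label{Forth}
\|x^{p/4}z_a^*z_bx^{p/4}\|_2^2=\langle\xi_{a,j_a},\xi_{b,j_b}\rangle\le n/\sqrt k.
\end{equation}
The element $z_axz_b^*$ is concentrated at $s_as_b^{-1}$.
Thus Lemma \ref{Ltest} gives, for every $[c_{ab}]\in M_n$,
\begin{equation}\label{Fk}
\Big\|\sum_{a,b}m(s_as_b^{-1})c_{ab}\,z_axz_b^*\Big\|_p\le\|m\|_{M_p(H)}\Big\|\sum_{a,b}c_{ab}\,z_axz_b^*\Big\|_p.
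\end{equation}

Now let $k\to\infty$ along a free ultrafilter.
We keep the names $x$ and $z_a$ for the resulting elements in the ultrapower.
Inequality (\ref{Fk}) still holds, and (\ref{Forth}) becomes $x^{p/4}z_a^*z_bx^{p/4}=0$ for $a\ne b$.
If $q$ is the support of $x$, it follows that $qz_a^*z_bq=\delta_{ab}q$.
Thus the $z_aq$ are partial isometries with initial projection $q$ and orthogonal ranges.
Consequently,
\[
\Big\|\sum_{a,b}d_{ab}\,z_axz_b^*\Big\|_p=\|d\otimes x\|_p=\|d\|_p
\]
for every $d\in M_n$, and (\ref{Fk}) is the desired estimate.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{T3}}]
For $u\in A_c(G)$, inequality (\ref{FCS}) and Proposition \ref{PSchur} give
\[
\|u\|_{M_p^{cb}(G)}\le\|u\|_{S_p}\le\|u\|_{M_p(G)}.
\]
By Lemma \ref{Lreg}(2) with $H=G$, we get $\|m\|_{M_p^{cb}(G)}\le\|m\|_{M_p(G)}$ for all $m\in L_\infty(G)$.
\end{proof}

\section{Groups with an Open Abelian Subgroup}

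Throughout this section, until the proofs of the main theorems, $G$ has an open abelian subgroup $A$.
We fix a dense subgroup $\Gamma$ and a function $u\in A_c(G)$.
Let
\[
N=\{s\in G:\text{ the centralizer of $s$ is open}\}.
\]
This is a normal subgroup containing $A$, so it is open.
Conjugation by an element of $N$ is the identity near $e$ and thus preserves Haar measure.
Hence the Plancherel weight of $G$ restricts to a trace on $VN(N)$.
The map $E=T_{1_N}$ is the weight-preserving conditional expectation.
Its range in $L_p(VN(G))$ is identified with the tracial space $L_p(VN(N))$ by $j_p(f)\leftrightarrow\la(f)$.

Given a finite set $F\subseteq G/N$, choose representatives $t_1,\dots,t_n\in\Gamma$ for its elements.
Define an operator on $L_p(M_n\otimes VN(N))$ by
\[
S_F([y_{ab}])=\big[T_{u(t_a\,\cdot\,t_b^{-1})}y_{ab}\big].
\]
Our first step is a relative form of the F{\o}lner argument of Neuwirth and Ricard \cite{NR}.

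\begin{lemma}\label{LFol}
If $G/N$ is amenable, then $\|u\|_{M_p(G)}\le\sup_F\|S_F\|$.
\end{lemma}

\begin{proof}
Define $\Phi:\cR\to M_n\otimes\cR$ and $\Psi:M_n\otimes\cR\to\cR$ by
\[
\Phi(x)=\big[E(\la(t_a)^*x\la(t_b))\big],\qquad
\Psi([y_{ab}])=\frac1n\sum_{a,b}\la(t_a)E(y_{ab})\la(t_b)^*.
\]
These maps are normal and completely positive, and they commute with the dual actions.
Since $E(\la(t_a^{-1}t_b))=\delta_{ab}$, both are unital, and
\[
(\operatorname{Tr}\otimes\tau)\circ\Phi=n\tau,\qquad\tau\circ\Psi\le n^{-1}\operatorname{Tr}\otimes\tau.
\]
By Lemma \ref{Lcore}, their norms on $L_p$ are at most $n^{1/p}$ and $n^{-1/p}$.
It follows from (\ref{Fcov}) that
\[
\Psi S_F\Phi=T_{uv_F},\qquad\text{where }v_F(s)=|sF\cap F|/|F|.
\]
Thus $\|uv_F\|_{M_p(G)}\le\|S_F\|$.
Along a F{\o}lner net, $v_F\to1$ uniformly on compact subsets of $G$, and the lemma follows.
\end{proof}

It remains to realize $S_F$ approximately inside $L_p(VN(\Gamma))$.
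Let $Z$ be an open subgroup of $A$ which is the product of some $\R^d$ with a compact group.
By the structure theorem for locally compact abelian groups, every open subgroup of $A$ contains such a $Z$.
Put $Z_0=\Gamma\cap Z$, and let $\Omega$ be the compact dual of the discrete group $Z_0$.
Then
\[
VN(Z)=L_\infty(\widehat Z),\qquad VN(Z_0)=L_\infty(\Omega),
\]
where $\la(z)$ corresponds to the function $\chi\mapsto\chi(z)$.
Restriction of characters is a continuous injective homomorphism $\widehat Z\to\Omega$ with dense range.
We use it to regard $\widehat Z$ as a subset of $\Omega$, but $\widehat Z$ keeps its own topology.

\begin{lemma}\label{Ltower}
Let $Q\subseteq\widehat Z$ be compact and let $V$ be a neighborhood of $1$ in $\Omega$.
Then there are a compact set $B\subseteq V$ and a probability measure $\mu$ on $B$ with the following properties.
\begin{enumerate}
\item Multiplication $Q\times B\to QB\subseteq\Omega$ is injective.
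It carries $d\gamma\,d\mu$ to a positive multiple of the Haar measure of $\Omega$ restricted to $QB$.
\item The projection $P=1_{QB}\in VN(Z_0)$ satisfies $P\la(t_a^{-1}t_b)P=0$ in $VN(\Gamma)$ for all $a\ne b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t\in\Gamma\setminus N$.
Say that a compact set $X\subseteq\Omega$ \emph{separates} $t$ if there is $z\in Z_0$ such that $z'=tzt^{-1}$ lies in $Z_0$ and the compact sets
\[
Y=\{\chi(z):\chi\in X\},\qquad Y'=\{\chi(z'):\chi\in X\}
\]
are disjoint.
In that case, $1_X\le1_{Y'}(\la(z'))$ and $\la(t)1_X\la(t)^*\le1_Y(\la(z'))$.
Hence $1_X\la(t)1_X=0$.
Moreover, $XW$ also separates $t$ for every sufficiently small compact neighborhood $W$ of $1$.
In particular, the set
\[
O_t=\{\beta\in\Omega:Q\beta\text{ separates }t\}
\]
is open.

We claim that $O_t$ is dense.
Let $O\subseteq\Omega$ be open and non-empty.
Since $\widehat Z$ is dense and $\Omega$ is compact, there is a finite set $X_0\subseteq\widehat Z$ with $X_0O=\Omega$.
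The compact set $QX_0^{-1}\subseteq\widehat Z$ is equicontinuous.
Thus there is a neighborhood $U$ of $e$ in $Z$ on which all its characters are within $1/2$ of $1$.
Since $t\notin N$ and $\Gamma$ is dense, there is $z\in Z_0\cap U$ such that $z'=tzt^{-1}$ lies in $U$ and differs from $z$.
Choose $\psi\in\Omega$ with $|\psi(z)-\psi(z')|\ge\sqrt3$, and write $\psi=\kappa\beta$ with $\kappa\in X_0$ and $\beta\in O$.
Every character in $Q\beta=Q\kappa^{-1}\psi$ is within $1/2$ of $\psi$ at both $z$ and $z'$.
Hence $\beta\in O_t$, which proves the claim.

We may therefore choose $\beta_0\in\Omega$ and a compact neighborhood $W$ of $1$ such that $\beta_0W\subseteq V$ and $Q\beta_0W$ separates every $t_a^{-1}t_b$ with $a\neq b$.
Then (2) holds for every compact $B\subseteq\beta_0W$.

To obtain (1), choose $d$ elements of $Z_0$ whose components in $\R^d$ form a basis.
They generate a discrete cocompact subgroup $L$ of $Z$.
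Let $\Omega_0$ be the annihilator of $L$ in $\Omega$.
The restriction map $\widehat Z\to\widehat L$ is open and has the discrete kernel $\widehat Z\cap\Omega_0$.
Hence it has a continuous local inverse $\sigma$ near $1$.
The homomorphism
\[
\widehat Z\times\Omega_0\to\Omega,\qquad(\gamma,\beta)\mapsto\gamma\beta
\]
is then a local homeomorphism, with local inverse $\chi\mapsto(\sigma(\chi|_L),\sigma(\chi|_L)^{-1}\chi)$.
It therefore preserves Haar measure, up to a fixed constant, on every compact set on which it is injective.

The set $Q^{-1}Q\cap\Omega_0$ is finite.
Choose a compact neighborhood $B_0\subseteq W$ of $1$ in $\Omega_0$ such that $B_0B_0^{-1}$ contains no non-trivial element of this set.
Then multiplication is injective on $Q\times B_0$.
We take $B=\beta_0B_0$, and we let $\mu$ be the translate of the normalized restriction to $B_0$ of the Haar measure of $\Omega_0$.
\end{proof}

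\begin{proposition}\label{Pab}
For every finite set $F\subseteq G/N$, we have $\|S_F\|\le\|u\|_{M_p(\Gamma)}$.
\end{proposition}

\begin{proof}
The operator $S_F$ is bounded, so it suffices to estimate it on a dense set.
Start with $y=[\la(f_{ab})]$, where $f_{ab}\in C_c(N)$.
The supports lie in a subgroup $N_1$ generated by $A$ and finitely many elements of $N$.
Choose $Z$ as above so that it commutes with these elements.
Then $Z$ is central in $N_1$, and we can write
\[
y=\sum_{r\in R}\la(r)y_r,\qquad y_r\in L_p(\widehat Z;M_n),
\]
where $R\subseteq\Gamma\cap N_1$ is a finite set whose elements are distinct modulo $Z$.
After a further approximation, we may assume that every $y_r$ is continuous with compact support.
We write $y(\gamma)=(y_r(\gamma))_{r\in R}$.

We first express the norms as integrals.
For $\chi\in\Omega$, the function equal to $\chi$ on $Z_0$ and to $0$ elsewhere defines a tracial state on the group algebra of $\Gamma\cap N_1$.
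Let $\pi_\chi$ be its GNS representation.
For $b=(b_r)\in M_n^R$, put
\[
\nu(\chi,b)=\Big\|\sum_rb_r\otimes\pi_\chi(r)\Big\|_p,
\]
where the norm is taken with respect to the tensor product of $\operatorname{Tr}$ and this trace.
The moments of $|\sum b_r\otimes\pi_\chi(r)|^2$ are continuous in $(\chi,b)$, and these operators are uniformly bounded for bounded $b$.
Thus $\nu$ is continuous.
For $y$ as above, and for $Y=\sum_r\la(r)Y_r\in M_n\otimes VN(\Gamma)$ with $Y_r\in L_\infty(\Omega;M_n)$, we have
\begin{equation}\label{Fnu}
\|y\|_p^p=\int_{\widehat Z}\nu(\gamma,y(\gamma))^p\,d\gamma,\qquad
\|Y\|_p^p=\int_\Omega\nu(\chi,Y(\chi))^p\,d\chi.
\end{equation}
Indeed, for even integers $p$ this follows by expanding the trace, since the coefficients commute with every $\la(r)$ and only the words in $R$ that lie in $Z_0$ contribute.
These moments determine the distributions of $|y|^2$ and $|Y|^2$ away from $0$, which gives (\ref{Fnu}) for all $p$.

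Next we describe the multiplier.
The function $z\mapsto u(t_arzt_b^{-1})$ belongs to $A(Z)$.
It therefore equals $\int k_{r,ab}(\gamma)\gamma(z)\,d\gamma$ for some $k_{r,ab}\in L_1(\widehat Z)$.
Thus $S_Fy=k\star y$, where
\[
(k\star y)_{r,ab}=\int_{\widehat Z}k_{r,ab}(\gamma)\,y_{r,ab}(\,\cdot\,\gamma)\,d\gamma.
\]
The same Bochner integral, taken in $L_p(\Omega)$, defines $k\star Y$.
If we put
\[
\Theta(Y)=\sum_{a,b}\la(t_a)Y_{ab}\la(t_b)^*\in VN(\Gamma),
\]
then (\ref{Fcov}) gives $T_u\Theta(Y)=\Theta(k\star Y)$.

Fix $\e>0$.
Choose $k'_{r,ab}\in C_c(\widehat Z)$ such that
\begin{equation}\label{Ftail}
\sum_{r,a,b}\|k_{r,ab}-k'_{r,ab}\|_1\,\|y_{r,ab}\|_p<\e,
\end{equation}
and put $y'=k'\star y$.
Let $Q\subseteq\widehat Z$ be a compact set containing the support of $y$ and the supports of all the translates $y(\,\cdot\,\gamma)$ with $\gamma\in\supp k'$.
By uniform continuity of $\nu$ on compact sets, there is a neighborhood $V$ of $1$ in $\Omega$ such that
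\begin{equation}\label{FV}
\Big|\Big(\int_Q\nu(\gamma\beta,w(\gamma))^p\,d\gamma\Big)^{1/p}-\|w\|_p\Big|\le\e
\qquad(\beta\in V,\ w\in\{y,y'\}).
\end{equation}
Take $B$, $\mu$ and $P$ from Lemma \ref{Ltower}.
For a continuous function $g$ supported in $Q$, define
\[
(Jg)(\gamma\beta)=c\,g(\gamma)\quad(\gamma\in Q,\ \beta\in B),\qquad Jg=0\text{ outside }QB.
\]
By Lemma \ref{Ltower}(1), the constant $c>0$ can be chosen so that $J$ is isometric from $L_p(Q)$ into $L_p(\Omega)$.
We apply $J$ to the coefficients of $y$ and $y'$.
For $w\in\{y,y'\}$, formula (\ref{Fnu}) gives
\[
\|Jw\|_p^p=\int_B\int_Q\nu(\gamma\beta,w(\gamma))^p\,d\gamma\,d\mu(\beta).
\]
By (\ref{FV}), the norms $\|Jw\|_p$ and $\|w\|_p$ differ by at most $\e$.

If both $g$ and $g(\,\cdot\,\gamma)$ are supported in $Q$, then $J(g(\,\cdot\,\gamma))=(Jg)(\,\cdot\,\gamma)$.
Hence $Jy'=k'\star Jy$, and (\ref{Ftail}) gives
\[
\|S_Fy-y'\|_p<\e,\qquad\|T_u\Theta(Jy)-\Theta(Jy')\|_p<\e.
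\]
Finally, $P$ commutes with every $\la(r)$, so $Jy$ and $Jy'$ belong to $M_n\otimes P\,VN(\Gamma)P$.
By Lemma \ref{Ltower}(2), $\Theta$ is a trace-preserving $*$-homomorphism on this algebra, and so it preserves $L_p$-norms there.
Combining these facts, we get
\[
\|S_Fy\|_p\le\|\Theta(Jy')\|_p+2\e\le\|T_u\Theta(Jy)\|_p+3\e
\le\|u\|_{M_p(\Gamma)}(\|y\|_p+\e)+3\e.
\]
Letting $\e\to0$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{T1}}]
Proposition \ref{Pres} with $K=G$ gives $\|m\|_{M_p(\Gamma)}\le\|m\|_{M_p(G)}$.
By Lemma \ref{Lreg}(2) with $H=\Gamma$, it suffices to prove the opposite inequality for $u\in A_c(G)$.
If $G$ has no open abelian subgroup, then (\ref{FCS}) and Proposition \ref{PSchur} give
\[
\|u\|_{M_p(G)}\le\|u\|_{S_p}\le\|u\|_{M_p(\Gamma)}.
\]
If $G$ has an open abelian subgroup, then $G/N$ is amenable, and Lemma \ref{LFol} and Proposition \ref{Pab} give
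\[
\|u\|_{M_p(G)}\le\sup_F\|S_F\|\le\|u\|_{M_p(\Gamma)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{T2}}]
The closure $K$ of $\pi(H)$ is amenable.
Let $\Gamma$ be $\pi(H)$ with the discrete topology, so that $\pi:H_d\to\Gamma$ is an isomorphism.
Applying Theorem \ref{T1} to $H$, and then Proposition \ref{Pres} to $K$, we obtain
\[
\|m\circ\pi\|_{M_p(H)}=\|m\circ\pi\|_{M_p(H_d)}=\|m\|_{M_p(\Gamma)}\le\|m\|_{M_p(G)}.
\]
If $\pi$ has dense range, then $G=K$ is amenable, and the last inequality is an equality by Theorem \ref{T1}.
\end{proof}

\section{Examples}

\begin{example}
Let $G=SO(3)$, and let $\mathbb F_2\subseteq G$ be a dense free subgroup.
For every continuous function $m$ on $G$, Theorems \ref{T1} and \ref{T3} give
\[
\|m\|_{M_p(\mathbb F_2)}=\|m\|_{M_p(G_d)}=\|m\|_{M_p(G)}=\|m\|_{M_p^{cb}(G)}.
\]
Here $VN(G)$ is a direct sum of matrix algebras, while $VN(\mathbb F_2)$ is not injective.
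\end{example}

\begin{example}
Every connected solvable Lie group satisfies the compactification theorem.
If the group is not abelian, all its bounded $L_p$ Fourier multipliers are completely bounded.
This covers the Heisenberg groups, the motion group of the plane and the $ax+b$ group.
By Theorem \ref{T2}, a continuous $L_p$ multiplier on $SL(n,\R)$ restricts without increase of norm to $SO(n)$.
It also restricts in this way to the group of upper triangular matrices, although that subgroup is not unimodular.
\end{example}

\begin{example}
Let $\ell$ be a prime, and let $\Z$ act on $\R$ and on $\mathbb Q_\ell$ by powers of $\ell$.
The groups $\R\rtimes\Z$ and $\mathbb Q_\ell\rtimes\Z$ have open abelian subgroups, and they have no lattices because they are not unimodular.
Both contain the Baumslag--Solitar group $\Z[1/\ell]\rtimes\Z$ as a dense subgroup.
On either group, the multiplier norm of a continuous symbol can therefore be computed on this finitely generated group.
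\end{example}

\begin{example}
Known results on free groups show that amenability cannot be omitted from Theorems \ref{T1} and \ref{T2}.
Let $\mathbb F_2\subseteq SL(2,\Z)$ act on the additive group $M_2(\R)$ by left multiplication, and put $G=M_2(\R)\rtimes\mathbb F_2$.
The dual action preserves Lebesgue measure, and it is free and proper on the conull set of invertible matrices.
If $X$ is a Borel fundamental domain, we obtain a trace-preserving isomorphism
\[
VN(G)\cong L_\infty(X)\,\overline\otimes\,B(\ell_2(\mathbb F_2)).
\]
Let $m_k(v,s)$ be $1$ if $s$ has word length at most $k$, and $0$ otherwise.
Under this isomorphism, $m_k$ acts as the Schur multiplier given by the ball of radius $k$.
These Schur multipliers are uniformly bounded on $S_p$ by a theorem of Gonz\'alez-P\'erez, Parcet, P\'erez Garc\'{\i}a and Wang \cite{GPPW}.
Hence $\sup_k\|m_k\|_{M_p(G)}<\infty$.
For $p>3$, however, the Fourier multipliers given by these balls are not uniformly bounded, as shown by Bo\.zejko and Fendler \cite{BF}.
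Thus
\[
\sup_k\|m_k\|_{M_p(G_d)}\ge\sup_k\|m_k\|_{M_p(\mathbb F_2)}=\infty.
\]
\end{example}

\end{document}
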